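# The Iwasawa main conjecture for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$, $n\ge3$, which is nearly ordinary at $p$. Under a regularity condition on the weight and hypotheses on the Galois representation, we construct the cyclotomic $p$-adic $L$-function of $\pi$, show that the Selmer group of $\pi$ is cotorsion, and prove both divisibilities of the main conjecture up to powers of $p$. No self-duality is assumed. For $n=3$ this is the main conjecture for the $p$-adic $L$-function of Loeffler and Williams.

The proof bounds the denominators of Eisenstein classes for $\mathrm{GL}_{n+1}$ by moving torsion classes into the boundary of a Siegel modular variety. It uses no Euler system in Galois cohomology.

## 1. Introduction

### 1.1. Context

Greenberg's main conjecture [Gre] predicts that a $p$-adic $L$-function generates the characteristic ideal of a Selmer group. It is known for $\mathrm{GL}_1$ [MW] and in wide generality for $\mathrm{GL}_2$ [Kat, SU]. The usual methods in higher rank start from a form on a Shimura variety, and so do not apply to a representation of general type.

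Loeffler and Williams [LW] constructed $p$-adic $L$-functions for such representations of $\mathrm{GL}_3$. Two questions remain: whether these functions exist for $\mathrm{GL}_n$, and whether they control Selmer groups. We answer both in regular weight, under the hypotheses below.

### 1.2. Our results

Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $\varepsilon$ be the cyclotomic character, which corresponds to $|\cdot|$, and let $\omega$ be its reduction.

We normalise a cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A)$ so that its infinitesimal character is given by integers $h_1>\dots>h_n$. Then $w=h_i+h_{n+1-i}$ is independent of $i$. Let $\rho=\rho_\pi$ be the Galois representation with the same unramified Euler factors [HLTT, Sch]. Put $m=\lfloor n/2\rfloor$, and write $d^+$ for the dimension of the invariants of complex conjugation. We say that $\pi$ is:

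- *nearly ordinary* if $\pi_p$ is a constituent of a principal series with characters $\alpha_i$ satisfying $v_p(\alpha_i(p))=-h_i$;
- *critical* if $h_m>0\ge h_{m+1}$ and $d^+(\rho)=m$;
- *spaced* if $h_i-h_{i+1}\ge2$ for all $i$, and $w\le-2$.

The condition on $d^+$ is automatic for even $n$ and is a parity condition for odd $n$ [CL]. A cohomological representation of regular highest weight $\lambda$ has critical spaced twists, provided $\lambda_m-\lambda_{m+1}\ge3$ when $n$ is even.

Let $\chi_i$ be the character of $G_{\mathbb Q_p}$ corresponding to $x\mapsto\alpha_i(x)x^{h_i}$. We assume the following form of local-global compatibility.

**(LG)** The representation $\rho|_{G_{\mathbb Q_p}}$ is upper triangular with diagonal $\chi_1,\dots,\chi_n$. The Euler factors of $\rho^\vee$ and $\pi^\vee$ agree at every $v\neq p$.

This is expected always, and is known for essentially self-dual $\pi$. For the condition at $p$ in general see [ACC+, §5] and [AHTW]. At $v\ne p$ it follows from [Var] if the parameter of $\pi_v$ has trivial monodromy.

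Let $E/\mathbb Q_p$ be a large finite extension with integers $\mathcal O$. Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension, and put $\Lambda=\mathcal O[[\Gamma]]$. Let $\mathbf T$ be a lattice in $\rho$, tensored with the inverse of the tautological character $G_{\mathbb Q}\to\Lambda^\times$. Let $F^+\mathbf T$ be the rank $m$ step of its flag.

The Selmer group consists of the classes in $H^1(\mathbb Q,\operatorname{Hom}(\mathbf T,\mu_{p^\infty}))$ which are unramified away from $p$ and vanish in $H^1(\mathbb Q_p,\operatorname{Hom}(F^+\mathbf T,\mu_{p^\infty}))$. Write $\mathcal X(\pi)$ for its Pontryagin dual.

**Conjecture A** (Coates–Perrin-Riou, Greenberg; with $p$ inverted). *Let $\pi$ be nearly ordinary, critical and spaced.*

*(i) There are $\Omega\in\mathbb C^\times$ and $L_p(\pi)\in\Lambda[1/p]$ such that, for all but finitely many finite-order characters $\eta$ of $\Gamma$,*
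$$\eta(L_p(\pi))=\prod_{i\le m}\gamma(0,\alpha_i\eta_p^{-1})^{-1}\cdot\frac{L^{(p)}(0,\pi\times\eta^{-1})}{\Omega}.$$

*(ii) The module $\mathcal X(\pi)$ is $\Lambda$-torsion, and $L_p(\pi)$ generates its characteristic ideal in $\Lambda[1/p]$.*

**Theorem A.** *Conjecture A holds if $n\ge3$, (LG) holds, and:*

- **(H1)** *$p>2n+3$ and $\bar\rho$ is absolutely irreducible;*
- **(H2)** *no $\bar\chi_i$ equals $1$ or $\omega$;*
- **(H3)** *for some unramified prime $q\ne p$, no two of the $n+1$ eigenvalues of $(\bar\rho\oplus1)(\mathrm{Frob}_q)$ have ratio $q$;*
- **(H4)** *there are $\tau_0,\tau_1\in G_{\mathbb Q(\mu_{p^\infty})}$ with $\dim\ker(\rho(\tau_i)-1)=i$.*

Hypothesis (H4) holds, for example, if the image of $\rho$ contains an open subgroup of $\mathrm{SL}_n(\mathbb Z_p)$. The other branches of the cyclotomic theory are obtained by twisting $\pi$ by powers of $\omega$.

**Corollary B.** *Let $\Pi$ be a unitary cohomological cuspidal representation of $\mathrm{GL}_3$ of weight $(a,0,-a)$, with $a\ge1$. Suppose that $\Pi\otimes\omega^i|\cdot|^{-1}$ satisfies the hypotheses of Theorem A. Then the corresponding branch of the measure $L_p^-(\Pi)$ of [LW] satisfies the main conjecture in $\Lambda[1/p]$. For every critical twist $V$ interpolated on this branch,*
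$$H^1_f(\mathbb Q,V)=H^1_f(\mathbb Q,V^\vee(1))=0.$$

**Corollary C.** *Let $f$ be a non-CM newform of weight at least $4$, and let $\Pi$ be the self-dual twist of $\mathrm{Sym}^{2m}f$ with trivial central character, $m\ge1$. Let $\theta\neq1$ be a Dirichlet character of conductor prime to the level, with $\theta(-1)=(-1)^m$. Then Conjecture A holds for $\Pi\otimes\theta|\cdot|^{-1}$ at all sufficiently large ordinary primes.*

### 1.3. Outline of the proof

We add one variable to $\Lambda$ for each member of a set $Q$ of auxiliary primes. Over the enlarged ring there are an analytic element $\mathcal L_Q$ and the determinant $a_Q$ of a Selmer complex. Ignoring Euler factors at bad primes, the proof has three steps.

1. We pair the Eisenstein class of $\eta\boxplus\pi$ on $\mathrm{GL}_{n+1}$ with a cusp form on $\mathrm{GL}_{n+2}$. This constructs $\mathcal L_Q$ by induction on the rank, and shows that $\mathcal L_Q$ divides the denominator of the class (§§3–4).
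2. Modulo integral classes, the Eisenstein class is a torsion class vanishing on one boundary face. Such classes extend to the boundary of the Siegel variety of genus $n+1$, and so are congruent to Siegel cusp forms. Ribet's method then shows that the denominator divides $a_Q$ (§6).
3. The quotient $a_Q/\mathcal L_Q$ is compatible with change of $Q$. At a given point we choose $Q$ so that $\mathcal L_Q$ vanishes to at least the order of $a_Q$. The quotient is therefore a unit (§§5, 7).

### 1.4. Relation to previous literature

The construction of [LW] has been extended to finite slope [DR], and an exceptional zero formula for it is proved in [BGW]. Divisibilities for symmetric squares are studied in [Urb, LZ]. We know of no earlier case of the main conjecture for representations of general type with $n\ge3$.

The link between Eisenstein denominators and Selmer groups is Harder's idea. Berger [Ber] developed it for Bianchi groups, bounding denominators by periods. The induction on rank in steps of two is Mahnkopf's [Mah]. The degree shifting in §6 is adapted from [ACC+], and the form of Ribet's method is that of [BC].

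Limits over auxiliary primes were used for Galois cohomology by Sweeting [Swe], and for $L$-values by Kriz and Nordentoft [KN]. The choice of primes in §5 follows Mazur–Rubin [MR] and Kurihara [Kur].

We rely on two results that we cite as preprints, [YZ] and [JLS]. We also use Arthur's classification [Art], whose remaining inputs are supplied by the preprints [AGIKMS, HD].

### 1.5. Possible generalisations

We do not compare $\mu$-invariants, and (H2) excludes exceptional zeros. Hypothesis (H4) excludes $\mathrm{SO}_{2m+1}$-valued representations and their cyclotomic twists.

The method needs $\eta\boxplus\pi$ to be cohomological. It therefore does not reach weight zero, where the known numerical examples of general type on $\mathrm{GL}_3$ lie. Removing this restriction seems to need a new idea.

## 2. Preliminaries

We enlarge $E$ freely, but never in a way that depends on the indices $\nu$ and $r$ below. A *constant* is a non-zero scalar independent of these indices and of the variable character $\eta$. We write $\mathbf e$ for the standard additive character, and $\mathcal N$ for the unipotent radical of the standard Borel subgroup. The letter $S$ denotes a finite set containing $p$ and all primes of ramification of the fixed data.

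### 2.1. Ordinary cohomology

Let $G$ be a product of general linear and symplectic groups, with diagonal torus $T$. Let $Y_G$ be its locally symmetric space at a neat level, formed with the connected maximal compact subgroup. Let $e(P)$ be the Borel–Serre face of a parabolic $P$, and $\bar e(P)$ its closure. For $\mathrm{GL}_a$, the group $\mathrm O(a)/\mathrm{SO}(a)$ splits cohomology into two *signs*.

Let $\mathrm{Iw}(p^r)$ and $\mathrm{Iw}_1(p^r)$ be the subgroups of $G(\mathbb Z_p)$ that are triangular and unitriangular modulo $p^r$. For a locally closed union $Z$ of faces put
$$\mathbf H_c^i(Z)=\varinjlim_r H^i_c\big(Z_{K^p\mathrm{Iw}_1(p^r)},E/\mathcal O\big)^{\mathrm{ord}}.$$
We omit the subscript for compact $Z$, and write $\mathbf H^i(Y_G)$ for the cohomology of the compactification.

These are modules over the algebra $\mathbb T_G$ generated by the good spherical operators, $\mathcal O[[T(\mathbb Z_p)]]$ and $T(\mathbb Q_p)$. We record an eigensystem as a Galois representation together with an ordered list of *ordinary characters* of $G_{\mathbb Q_p}$. For a cusp form these are the diagonal characters, subrepresentation first. On $\mathrm{GL}_a$, the representation $\rho_\pi$ labels the cohomological twist $\pi|\det|^{(a+1)/2}$. We use three standard facts.

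**(O1)** The dual of $\mathbf H_c^*(Z)$ is the homology of a perfect complex over $\mathcal O[[T(\mathbb Z_p)]]$. Its specialisation at a dominant locally algebraic weight computes classical ordinary cohomology of that weight. Inserting an algebraic coefficient system in the definition gives the same module. See [Hid], [KT, §6] and [ACC+, §5.2].

**(O2)** Maximal ideals occurring in these groups have residual Galois representations, compatibly with parabolic induction [Sch, Ch. V].

**(O3)** Let $P=MU$ be a standard parabolic of $G=\mathrm{Sp}_{2a}$. Let $Z\subset\bar e(P)$ be the preimage of a locally closed union of faces $Z_M$ for $M$. Then $\mathbf H^i_c(Z)$ has a filtration indexed by the minimal representatives $x$ of $W_M\backslash W_G$. The piece indexed by $x$ is a sum, over $P(\mathbb A_f^p)\backslash G(\mathbb A_f^p)/K^p$, of the sign $+$ parts of groups
$$\mathbf H_c^{i-d(x)}(Z_M),\qquad d(x)=\#\{\text{roots }\alpha\text{ of }U: x^{-1}\alpha>0\}.$$
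Spherical operators act through the Satake transform, and $x$ permutes the ordinary characters. Maps induced from $M$ are strict for these filtrations.

Fact (O3) is the computation of [ACC+, §§5.3–5.4]; see [Hau] for general split groups. We recall the reason. At infinite level at $p$ the nilmanifold fibres are acyclic, so the complex for $Z$ is parabolically induced. Each step of its Bruhat filtration is a filtered union of $\mathcal N(\mathbb Z_p)$-equivariant direct summands, so the filtration stays exact on cohomology. On the cell of $x$, only the top cohomology of $U\cap x\mathcal N(\mathbb Z_p)x^{-1}$ survives the ordinary projector. Strictness follows by applying the exactness to the cone of the map.

### 2.2. Siegel modular varieties

Let $X=Y_{\mathrm{Sp}_{2a}}$, with a principal congruence subgroup as tame level, and put $d=a(a+1)/2$. A maximal ideal $\mathfrak m$ is *generic* if, at some good prime $q\nmid 2p$, no root of $\mathrm{SO}_{2a+1}$ takes the value $q$ on its Satake parameter.

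**Theorem 2.1** (Yang–Zhu [YZ, Thm. 1.5]). *If $p>2a$ and $\mathfrak m$ is generic, then $H^i(X,\overline{\mathbb F}_p)_{\mathfrak m}=0$ for $i<d$, and $H^i_c(X,\overline{\mathbb F}_p)_{\mathfrak m}=0$ for $i>d$.*

The cited result concerns the Shimura variety of $\mathrm{GSp}_{2a}$, of which $X$ is a connected component.

A cohomological cuspidal representation $\Pi$ of $\mathrm{Sp}_{2a}$ has a transfer to $\mathrm{GL}_{2a+1}$ [Art], and hence a semisimple Galois representation $r_\Pi$ [CH]. Call $\Pi$ *very regular* if its weight is sufficiently far from the walls and it is ordinary at level $\mathrm{Iw}(p)$. Its transfer is then a sum of unitary cuspidal representations, and $\Pi_p$ is unramified. So $r_\Pi$ is crystalline. By weak admissibility it is triangular on $G_{\mathbb Q_p}$, with the ordinary characters of $\Pi$ on the diagonal.

### 2.3. Auxiliary primes

Fix a non-principal ultrafilter on the positive integers $\nu$. Limits in $\nu$, and the phrase "almost all $\nu$", refer to it.

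An *ultraprime* is a sequence $\ell=(\ell_\nu)$ of primes with $\ell_\nu\equiv1\pmod{p^\nu}$. We usually omit the index. Let $\Delta_{\ell,\nu}$ be the Galois group of the degree $p^\nu$ subfield of $\mathbb Q(\mu_{\ell_\nu})$, with a chosen generator. For a finite set $Q$ of ultraprimes, distinct for each $\nu$, put
$$\Delta_{Q,\nu}=\prod_{\ell\in Q}\Delta_{\ell,\nu},\qquad \Lambda_{Q,\nu}=\Lambda[\Delta_{Q,\nu}],\qquad \Lambda_Q=\Lambda[[y_\ell:\ell\in Q]].$$
Sending $1+y_\ell$ to the chosen generator makes $\Lambda_{Q,\nu}$ a quotient of $\Lambda_Q$. By compactness, any sequence of elements of the rings $\Lambda_{Q,\nu}$ has a limit in $\Lambda_Q$.

Likewise, a sequence of finite free complexes of bounded total rank has a limit. Modulo any open ideal, this agrees with the $\nu$-th complex for almost all $\nu$. Exact sequences and duality pairings therefore pass to the limit.

A *point* is a continuous character $z:\Gamma\to\overline{\mathbb Q}_p^\times$. We extend it to $\Lambda_Q$ by $y_\ell\mapsto0$. The localisation $R_{Q,z}$ of $\Lambda_Q$ at its kernel is a regular local ring.

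From now on $\eta$ is a finite-order character of $\Gamma\times\Delta_{Q,\nu}$, viewed as an even Hecke character. Consider sequences $F=(F_\nu)$ of functions of $\eta$, defined when the conductor of $\eta_p$ exceeds a bound independent of $\nu$.

We call $F$ *bounded* if $F_\nu(\eta)=c\,\eta(G_\nu)$ for a constant $c$ and elements $G_\nu\in\Lambda_{Q,\nu}$. We call it *regular at $z$* if $DF$ is bounded for some sequence $D_\nu\in\Lambda_{Q,\nu}$ whose limit is non-zero at $z$. It then has a well-defined limit in $R_{Q,z}$. This limit is compatible with sums, products, and setting $y_\ell=0$.

## 3. Eisenstein classes for $\mathrm{GL}_{n+1}$

In this section $\pi$ is any nearly ordinary, critical, spaced representation of rank $n$, with $p>n+1$. If $n=1$ we assume $w\le-4$. We also allow $n=0$, where the class below is the function $\eta$ and $1$ is a denominator.

### 3.1. Definition of the classes

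Put $N=n+1$ and $b=\lfloor N^2/4\rfloor$. Let $Y=Y_{\mathrm{GL}_N}$, and let $P$ and $P'$ be the standard parabolics of types $(1,n)$ and $(n,1)$. The normalised induction $\Sigma_\eta=\operatorname{Ind}_P(\eta\otimes\pi)$ has the regular infinitesimal character
$$(k_1,\dots,k_N)=(h_1,\dots,h_m,0,h_{m+1},\dots,h_n).$$

Its archimedean component is independent of $\eta$. It contains an irreducible generic representation $\Sigma_\infty^\circ$, cohomological for a coefficient system $\mathcal V$. For even $n$ this is the whole component. For odd $n$, criticality implies that the principal series formed from $\eta_\infty$ and the one-dimensional part of $\pi_\infty$ contains a discrete series of $\mathrm{GL}_2(\mathbb R)$, and we induce from that. Fix a class $\zeta$ of pure sign in the degree $b$ cohomology of $\Sigma^\circ_\infty$.

Let $x_j$ be the minimal Weyl representative for $P$ that moves the first coordinate to the $j$-th place. We choose sections $f_v\in\Sigma_{\eta,v}$ as follows.

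- Outside $S\cup Q$ take the normalised spherical section.
- For $\ell\in Q$, let $K_0(\ell)$ be the parahoric of $P'$. Take $f_\ell$ supported on $Px_NK_0(\ell)$, transforming by $\eta_\ell$ of the last diagonal entry, with $f_\ell(x_N)$ the spherical vector.
- For $v\in S\setminus\{p\}$, take any section whose restriction to $\mathrm{GL}_N(\mathbb Z_v)$ is a fixed Laurent polynomial in $\eta_v(v)$.
- At $p$ the ordinary subspace is a line, because the $k_i$ are distinct. Take $f_p$ on this line, with $f_p(x_{m+1})$ equal to a fixed ordinary vector $v^\circ$ of $\pi_p$. The proof of Lemma 3.2 shows that this is possible.

Let $\mathrm{Eis}(\eta)\in H^b(Y,\mathcal V)$ be the class of the Eisenstein series attached to $\zeta\otimes\bigotimes f_v$.

**Lemma 3.1.** *On the generalised spherical eigenspace of $\Sigma_\eta$, restriction $H^*(Y,\mathcal V)\to H^*(\bar e(P),\mathcal V)$ is an isomorphism. For $n=1$ this holds on the sign occurring in $H^1$.*

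*Proof.* For $n=1$ this is classical: the boundary classes in degrees $0$ and $1$ have opposite signs.

Let $n\ge2$. By the classification theorems of Jacquet–Shalika and Mœglin–Waldspurger, together with [Fra], the eigensystem is not interior. For the same reason it occurs on no faces except $e(P)$ and $e(P')$.

Since $P$ is not self-associate, the Eisenstein series are holomorphic at our point of the positive chamber, and their constant term along $P$ is the inducing section. So restriction to $e(P)$ is onto [Schw]. In the same way, restriction to $e(P')$ is onto for $\Sigma_\eta^\vee$.

By Poincaré duality, the images in boundary cohomology for $\Sigma_\eta$ and $\Sigma_\eta^\vee$ are exact annihilators of each other. Their dimensions thus add up to the dimension of the $\Sigma_\eta$-part of $H^*(e(P))\oplus H^*(e(P'))$. Both surjections are therefore bijections. ∎

### 3.2. Integrality at the boundary

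Put $\mathcal G_r=\Gamma/\Gamma^{p^r}\times\Delta_{Q,\nu}$. Let $K_0$ be the level which is $K_0(\ell)$ at $Q$, a fixed small pro-$v$ group at $v\in S\setminus\{p\}$, and $\mathrm{Iw}(p^{r'})$ at $p$, with $r'$ large. The characters by which $K_0$ acts on our sections interpolate to one character with values in $\mathcal O[\mathcal G_r]^\times$. This defines a local system.

**Lemma 3.2.** *After multiplying $\zeta$ by a constant, the restrictions to $\bar e(P)$ of the classes $\mathrm{Eis}(\eta)$, for $\eta$ a character of $\mathcal G_r$, are the specialisations of one spherical eigenclass*
$$\beta\in H^b\big(\bar e(P)_{K_0},\mathcal V_{\mathcal O}\otimes\mathcal O[\mathcal G_r]\big)^{\mathrm{ord}}.$$

*Proof.* The face is a union of locally symmetric spaces for $P$, indexed by $g\in P(\mathbb A_f)\backslash\mathrm{GL}_N(\mathbb A_f)/K_0$. On the piece indexed by $g$, a section $f$ gives the product of two factors. One is the function $\eta$ of the first diagonal entry. The other is a class depending linearly on $f(g)\in\pi_f$, and not otherwise on $\eta$.

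First replace $f_p$ by the section $f_p'$ supported on $Px_{m+1}\mathrm{Iw}(p^{r'})$ with $f_p'(x_{m+1})=v^\circ$. The values $f(g)$ at suitable representatives are then combinations of finitely many fixed vectors, with monomials in the $\eta_v(v)^{\pm1}$ as coefficients. The classes of these vectors are pulled back from one fixed space for $P$. There, a constant multiple of each is an integral eigenclass. Multiplying by the tautological character gives an integral eigenclass $\beta'$.

Let $\beta$ be the ordinary projection of $\beta'$. The section $f'_p$ vanishes on the boundary of the Bruhat cell of $x_{m+1}$, and within that cell it is supported on $Px_{m+1}\mathcal N(\mathbb Z_p)$. The Hecke operators at $p$ preserve these properties and act on the value $v^\circ$ by the ordinary eigenvalues. The projection of $f'_p$ therefore still has value $v^\circ$ at $x_{m+1}$, and so is $f_p$. ∎

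By Lemmas 3.1 and 3.2, $\mathrm{Eis}(\eta)$ is $\mathrm{Gal}(\overline E/E)$-equivariant in $\eta$. So for $D\in\Lambda_{Q,\nu}$ and $g\in\mathcal G_r$ we have $E$-rational classes
$$\mathrm{Eis}_{D,g}=|\mathcal G_r|^{-1}\sum_\eta\eta(g)^{-1}\eta(D)\,\mathrm{Eis}(\eta).$$

**Definition 3.3.** The element $D$ is a *denominator* if every $\mathrm{Eis}_{D,g}$ becomes integral at some level which is deeper at $S\cup Q$ and of the form $\mathrm{Iw}_1(p^{r'})$ at $p$.

The denominators form an ideal of $\Lambda_{Q,\nu}$.

### 3.3. A first bound

**Proposition 3.4.** *Suppose that $1$ is not an eigenvalue of $\bar\rho_\pi(\mathrm{Frob}_\ell)$ for any $\ell\in Q$. Then there are denominators $D_\nu$ whose limit vanishes at only finitely many points. They depend on the sections at $S\setminus\{p\}$ only through their level.*

*Proof.* Let $C_\nu$ be the perfect $\Lambda_{Q,\nu}$-complex computing the ordinary cohomology of the pair $(\overline Y,\bar e(P))$, with the coefficients and sign used above. Localise it at the maximal ideal given by the sections $f_\ell$ in the commutative Bernstein algebra of $P'$ at the primes of $Q$. Let $C$ be the analogous complex for $Q=\emptyset$.

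We claim that the trace identifies $C_\nu\otimes_{\Lambda_{Q,\nu}}\Lambda$ with a direct summand of $C$. This can be checked over the residue field, one prime at a time. As $\ell\equiv1\pmod p$, the Iwahori–Hecke algebra is the group algebra of $\mathbb Z^N\rtimes S_N$. As $p>N$, parahoric and hyperspecial cohomology are the $S_n$- and $S_N$-invariants of Iwahori cohomology. The last Bernstein eigenvalue differs from the others. So after localisation at the centre, Iwahori cohomology is induced from the $S_n$-module we selected, and the claim follows.

In particular the $C_\nu$ have bounded rank. Fix a finite-order character $\eta_0$ of $\Gamma$. By Lemma 3.1 there is a spherical operator $t$ whose eigenvalue on $\Sigma_{\eta_0}$ does not occur in $H^*(C\otimes_{\eta_0}\overline E)$. Let $t_\nu\in\Lambda_{Q,\nu}$ interpolate its eigenvalues on the $\Sigma_\eta$, and let $C'_\nu$ be the cone of $t-t_\nu$ on $C_\nu$.

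The cohomology of $C'_\nu\otimes_{\eta_0}\mathcal O$ is killed by a fixed power of $p$. Hence the limit complex is exact at $\eta_0$. Choose a minor of each differential which witnesses its rank at $\eta_0$. Inverting these minors makes any complex with these ranks contractible. Applying this to the universal such complex, we find that a fixed power $D_\nu$ of their product is null-homotopic on $C'_\nu$. The limit of $D_\nu$ is non-zero at $\eta_0$.

It follows that $D_\nu\beta$ lifts to an integral class on $Y$ killed by $t-t_\nu$. If $\eta(D_\nu)\ne0$, such a lift is unique after specialisation at $\eta$, so it equals $\eta(D_\nu)\mathrm{Eis}(\eta)$. Thus $D_\nu^2$ is a denominator. ∎

## 4. Constructing the measure

### 4.1. Auxiliary representations

Let $\pi$ be as in §3. Let $\varphi$ be a nearly ordinary, critical cuspidal representation of $\mathrm{GL}_{n+2}$, with invariants $h'_i$, $w'$, $\alpha'_i$. We call $(\varphi,\pi)$ *neighbours* if:

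- $w'=w+2$;
- $h'_i>k_i\ge h'_{i+1}$ for $1\le i\le N$;
- $h'_i-h_j\neq1$, unless $n$ is odd and both are the middle weights.

**Lemma 4.1.** *Suppose $n\ge2$ and $p>2n+3$. Then $\pi$ has a neighbour of rank $n+2$, and a spaced neighbour of rank $n-2$.*

*Proof.* For the upper neighbour take purity weight $w+2$ and first weights $h_1+2,\dots,h_m+2,h_m$. For the lower one take purity weight $w-2$ and first weights $h_1-2,\dots,h_{m-1}-2$. Purity determines the other weights. The required inequalities follow from $h_i-h_{i+1}\ge2$ and $w\le -2$.

It remains to realise given pure regular weights by a nearly ordinary cuspidal representation. The parity can then be corrected by a quadratic twist. Ranks $0$ and $1$ are trivial.

In even rank, take a cyclic CM field of that degree in which $p$ splits completely. Induce an algebraic Hecke character with the given infinity type [AC].

In rank $2j+1\ge3$, choose an elliptic curve with good ordinary reduction at $p$ and surjective mod $p$ representation. Its $2j$-th symmetric power is automorphic [NT] and descends to $\mathrm{Sp}_{2j}$ [Art]. The resulting maximal ideal has irreducible Galois representation, so it does not occur in the boundary by (O2). It is generic, as one sees from a Frobenius acting on the $p$-torsion as a scalar of determinant $\neq1$.

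By Theorem 2.1 and (O1), the dual of the localised ordinary cohomology is non-zero and free over its component of weight space. Every dominant weight lies on that component after a tame twist. We obtain an ordinary cusp form of the required weight. Its transfer is cuspidal, because its Galois representation is irreducible. It is nearly ordinary, because transfer respects cuspidal support [Xu]. A twist by a power of $|\cdot|$ adjusts the purity weight. ∎

### 4.2. The Rankin–Selberg pairing

For $\ell\in Q$ put $g_\ell(\eta)=-\sum_{a\in\mathbb F_\ell^\times}\eta_\ell(a)\mathbf e(a/\ell)$. This equals $1$ if $\eta_\ell$ is unramified. For any nearly ordinary critical $\pi$ define
$$F_{\pi,Q}(\eta)=\prod_{\ell\in Q}g_\ell(\eta)^{n-m}\prod_{j>m}\gamma(1,\eta_p\alpha_j^{-1})^{-1}\cdot L^{\{p\}\cup Q}(1,\pi^\vee\times\eta).$$
Let $P_v$ interpolate the inverse Euler factor $L(1,\pi_v^\vee\times\eta_v)^{-1}$ for unramified $\eta_v$. Then
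$$F_{\pi,Q}|_{y_\ell=0}=P_\ell\,F_{\pi,Q\setminus\{\ell\}}.\tag{4.1}$$
We also put $F^S_{\pi,Q}=F_{\pi,Q}\prod_{v\in S\setminus\{p\}}P_v$.

Say that neighbours $(\varphi,\pi)$ are in *general position* if every $\alpha_j/\alpha'_i$ is ramified and $L(1,\varphi_v^\vee\times\pi_v)$ is finite for all $v\in S$. This holds after twisting either one by any character of $\Gamma$ of large finite order.

**Proposition 4.2.** *Let $(\varphi,\pi)$ be neighbours in general position. Suppose that $\bar\rho_\varphi(\mathrm{Frob}_\ell)$ and $\bar\rho_\pi(\mathrm{Frob}_\ell)$ have no common eigenvalue for $\ell\in Q$. There is a choice of $\zeta$, depending only on $\varphi_\infty$ and $\pi_\infty$, with the following property.*

*For $v\in S\setminus\{p\}$, let $Z_v(\eta)$ be the local Rankin–Selberg integral of $f_v$ against a fixed Whittaker function for $\varphi_v^\vee$. Then for any denominators $D_\nu$, the sequence*
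$$\eta\longmapsto\eta(D_\nu)\,\frac{F^S_{\varphi,Q}(\eta)}{F^S_{\pi,Q}(\eta)}\prod_{v\in S\setminus\{p\}}Z_v(\eta)$$
*is bounded.*

*Proof.* We pair the cohomological twists $\varphi^\vee|\det|^{-N/2}$ and $\Sigma_\eta|\det|^{(N+1)/2}$. Their Rankin–Selberg $L$-value at $1/2$ is $L(1,\varphi^\vee\times\eta)L(1,\varphi^\vee\times\pi)$.

*Test vectors.* For $\varphi^\vee$ use spherical vectors outside $S\cup Q$, and the ordinary vector at $p$. At $\ell\in Q$, let $K(\ell)\subset\mathrm{GL}_N(\mathbb Z_\ell)$ be the principal congruence subgroup, and put $s_a=\operatorname{diag}(a^N,\dots,a)$. Use the Whittaker function $W_\ell$ whose restriction to $\mathrm{GL}_N$ is right $K(\ell)$-invariant, is supported on $\bigcup_{a\in\mathbb F_\ell^\times}\mathcal Ns_aK(\ell)$, and takes the value $\mathbf e(a/\ell)$ at $s_a$.

Over $\mathcal O[\mu_{\ell^\infty}]$, the translates of the normalised spherical vector span a module containing every integral Kirillov function of compact support modulo $\mathcal N$. This is the bottom step of the Bernstein–Zelevinsky filtration [EH, §3.1]. The function $W_\ell$ is fixed by the usual Galois action on the Whittaker model. By unramified descent, it is an $\mathcal O$-combination of translates of the spherical vector.

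So, up to a constant, our vector defines an integral compactly supported class $[\varphi]$ of degree $\lfloor(N+1)^2/4\rfloor$.

*The linear form.* Let $z_a\in\mathrm{GL}_a(\mathbb Z)$ be the matrices of [LLSS, §1.3]. The pair $(z_{N+1},z_N)$ lies in the open $\mathrm{GL}_N$-orbit on the product of the two flag varieties, and has trivial stabiliser over every field. Put $t_a=\operatorname{diag}(p^{a-1},\dots,p,1)$, and let $U$ denote its normalised Hecke operator. Let $J_r$ be the group of $h\equiv1\pmod{p^r}$ in $\mathrm{GL}_N(\mathbb Z_p)$ such that
$$t_a^{-r}z_ahz_a^{-1}t_a^r\in\mathrm{Iw}_1(p^r)\qquad(a=N,N+1).$$

For an ordinary class $c$ on $Y$ and large $r$, set
$$\mathcal M_r(c)=\operatorname{vol}(J^p)\int\big(z_{N+1}^{-1}t_{N+1}^rU^{-r}[\varphi]\big)\cup\big(z_N^{-1}t_N^rU^{-r}c\big).$$
The integral is over $\mathrm{GL}_N(\mathbb Q)\backslash\mathrm{GL}_N(\mathbb A)/\mathrm{SO}(N)J^pJ_r$. Here $J^p$ is any small enough level which is pro-$v$ at $v\in (S\cup Q)\setminus\{p\}$, and measures are chosen so that its volume is a $p$-adic unit.

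The $t_a$ act on coefficient lattices with the usual integral normalisation. The coefficients are contracted by a fixed integral invariant form, which exists by interlacing. Hence $\mathcal M_r$ takes integral classes to $\mathcal O$.

*Local integrals.* The number $\mathcal M_r(\mathrm{Eis}(\eta))$ unfolds to a product of local integrals, which we now compute.

Outside $S\cup Q$, the Casselman–Shalika formula gives
$$L^{S\cup Q}(1,\varphi^\vee\times\eta)\,L^{S\cup Q}(1,\varphi^\vee\times\pi)\big/L^{S\cup Q}(1,\pi^\vee\times\eta).$$

At $\ell\in Q$, the Whittaker function of $f_\ell$ takes the value $\eta_\ell(a)$ at $s_a$. The integral is therefore $g_\ell(\eta)$ times a unit independent of $\eta$.

At infinity the factor is independent of $\eta$. By [JLS, Thm. 1.6(b)], the archimedean modular symbol, normalised by its $L$-factor, is non-zero for any pair of generic cohomological representations with interlacing weights. Interlacing also makes that $L$-factor finite. We choose $\zeta$ and the archimedean class of $\varphi^\vee$ so that this factor is non-zero.

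At $p$, let $\sigma=(\alpha_1,\dots,\alpha_m,\eta_p,\alpha_{m+1},\dots,\alpha_n)$ and $\beta_i=(\alpha'_{n+3-i})^{-1}$. Induce $\sigma$ and $\beta$ from the lower triangular Borel $\overline B$. In these models the ordinary vectors are the functions supported on $\overline B\,\mathcal N(\mathbb Z_p)$ with value $1$ at the identity.

After conjugating by the long Weyl element, apply the standard intertwining operator that moves $\eta_p$ past $\alpha_{m+1},\dots,\alpha_n$. It sends the ordinary vector for $\sigma$ to a constant multiple of $f_p$, since at $x_{m+1}$ its defining integral is over a fixed compact group. By the rank one local coefficient formula [Sha], it multiplies the Whittaker function by a constant times
$$\prod_{j>m}\gamma(1,\eta_p\alpha_j^{-1}).$$

By [LLSS, Thm. 1.6(b)], the integral of two sections over the open orbit equals their Rankin–Selberg integral times $\pm\prod_{i+j\le N+1}\gamma(1,\beta_i\sigma_j)$. The sign is independent of $\eta$, as $\eta_p(-1)=1$. For our translated sections the integrand on the orbit is supported on $J_r$, so the identity extends to our parameters by analytic continuation.

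The integrand is constant on $J_r$, equal to the $r$-th power of the product of the two unnormalised Hecke eigenvalues. This cancels the operators $U^{-r}$ and the normalisation of the $t_a$, while $\operatorname{vol}(J_r)$ cancels on passing to adelic measure. The gamma factors with $j\ne m+1$ are constants, by general position. Those with $j=m+1$ are exactly the ones in $F_{\varphi,Q}$.

*Conclusion.* In the unitary normalisation, $L(1,\varphi^\vee\times\pi)$ is a value at $0$. The condition on $h'_i-h_j$, together with criticality when $n$ is odd, makes its archimedean factor finite. So $L^S(1,\varphi^\vee\times\pi)\neq0$, by general position, the functional equation, and non-vanishing at $1$ [Sha]. Its Euler factors at $Q$ are $p$-adic units by hypothesis.

For each $r$, and $r'$ large, the element $\sum_g\mathcal M_{r'}(\mathrm{Eis}_{D_\nu,g})[g]$ lies in $\mathcal O[\mathcal G_r]$. At sufficiently ramified $\eta$ it takes the stated values, up to a constant and a unit of $\mathcal O$ depending only on $\nu$. A limit point as $r\to\infty$ gives the required element of $\Lambda_{Q,\nu}$. ∎

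### 4.3. Induction on the rank

**Proposition 4.3.** *Consider a chain of successive neighbours starting in rank $0$ or $1$, with last member $\varphi$ of rank at least $2$. Suppose that, for each $\ell\in Q$, the residual Frobenius eigenvalues of every member but the last differ from $1$ and from those of the next member. Then $F_{\varphi,Q}$ is regular at every point.*

*Proof.* In rank $0$ we have $F=1$. In rank $1$, let $\Theta_{Q'}$ be the Kubota–Leopoldt element interpolating $L^{\{p\}\cup Q'}(0,\pi\eta^{-1})$. Let $e_\ell$ be the idempotent of the trivial character of $\Delta_{\ell,\nu}$. The functional equation shows that $F_{\pi,Q}$ is a constant times a unit times
$$\sum_{Q'\subset Q}\ \prod_{\ell\in Q\setminus Q'}\big((\ell^{-1}-1)e_\ell\big)\cdot\Theta_{Q'}.$$
Each $(\ell-1)e_\ell$ is integral. So this is regular away from at most one point.

Now let $(\varphi,\pi)$ be neighbours, with $F_{\pi,Q}$ regular at all but finitely many points. Fix a point $z$. We show that $F_{\varphi,Q}$ is regular at $z$.

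For $v\in S\setminus\{p\}$, the local integrals are Laurent series in $v^{-s}$ whose coefficients are Laurent polynomials in $X=\eta_v(v)$. Take $X$ transcendental over a countable field of definition. The induced representation is then irreducible. By [JPSS], the product of the local $L$-factors of $\varphi^\vee\times\eta$ and $\varphi^\vee\times\pi$ is a finite combination of local integrals.

Clearing denominators, we express $q_v(X)$ times this product as a finite combination of local integrals. Here $q_v$ is a non-zero polynomial, and the coefficients are Laurent polynomials in $X$ and $v^{-s}$.

Twist $\pi$ by a character $\eta'$ of $\Gamma$ of large finite order. This translates $F_{\pi,Q}$, the $q_v$, and the denominators $D_\nu$ of Proposition 3.4 by $\eta'$. We may therefore assume that the pair is in general position, that $F_{\pi,Q}$ is regular at $z$, and that $\lim D_\nu$ and the $q_v$ are non-zero at $z$.

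By Proposition 4.2, $D\prod q_v\cdot F_{\varphi,Q}/F^S_{\pi,Q}$ is bounded. Hence $F_{\varphi,Q}$ is regular at $z$. ∎

From now on $\pi$ is the representation of Theorem A. By Lemma 4.1, choose a chain of neighbours from rank $0$ or $1$ through $\pi$ to a representation of rank $n+2$. Let $\mathbb F$ be a finite field containing all eigenvalues of all their residual representations. Choose a Dirichlet character $\xi$ of prime order greater than $n+3$ and prime to $p\,|\mathbb F^\times|$, ramified only at one new prime.

Suppose that $\xi(\ell)\neq1$ for all $\ell\in Q$, and twist the member of rank $j$ by $\xi^{j+1}$. Call the resulting top member $\varphi$. Proposition 4.3 applies to this chain. It also applies to the chain consisting of the twisted members of rank less than $n$ followed by $\pi$ itself. We obtain the following.

**Corollary 4.4.** *For such $Q$, both $F_{\pi,Q}$ and $F_{\varphi,Q}$ are regular at every point.*

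Write $\mathcal L_Q$ and $\mathcal L^S_Q$ for the limits of $F_{\pi,Q}$ and $F^S_{\pi,Q}$. The element $\mathcal L_\emptyset\in\operatorname{Frac}\Lambda$ has no poles, so it lies in $\Lambda[1/p]$. It is non-zero, since it interpolates $L$-values at a point with real part at least $1$ in the unitary normalisation. The same holds for $\varphi$.

By the functional equation, a unit multiple of $\mathcal L_\emptyset$ satisfies Conjecture A(i). We take this as $L_p(\pi)$.

## 5. Selmer complexes

### 5.1. Definitions

Let $W$ be a representation of $G_{\mathbb Q}$ unramified outside $S$, with a $G_{\mathbb Q_p}$-stable subspace $F^+$. Twist a lattice in $W$ by the inverse tautological character into $\Lambda_{Q,\nu}^\times$. Form its Selmer complex [Nek], with the condition $F^+$ at $p$, the unramified condition at $S\setminus\{p\}$, and no condition at $Q$.

These complexes are perfect, of rank bounded independently of $\nu$. Let $C_Q(W)$ be their limit. Define $C_Q^S(W)$ in the same way, with no condition at $S\setminus\{p\}$.

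For $W=\rho$, criticality gives Euler characteristic zero, and (H1) gives residual vanishing in degrees $0$ and $3$. So these complexes are represented by square matrices in degrees $1$ and $2$. Call their determinants $a_Q$ and $a_Q^S$.

Removing an unramified condition multiplies the determinant by the inverse Euler factor of the Tate dual. By (LG), up to units of $\Lambda_Q[1/p]$ we have
$$a_Q^S=a_Q\prod_{v\in S\setminus\{p\}}P_v,\qquad a_Q|_{y_\ell=0}=P_\ell\,a_{Q\setminus\{\ell\}}.\tag{5.1}$$

Poitou–Tate duality and (H2) identify $H^2(C_\emptyset(\rho))[1/p]$ with $\mathcal X(\pi)[1/p]$. We must therefore prove that $a_\emptyset$ and $\mathcal L_\emptyset$ generate the same ideal of $\Lambda[1/p]$.

### 5.2. Choice of primes

Fix $\zeta$ as in Proposition 4.2 for the pair $(\varphi,\pi)$. By Chebotarev's theorem we may take the prime $q$ of (H3) odd and unramified for all data so far.

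Choose a Dirichlet character $\psi_0$, ramified only at new primes, as the product of two characters. The first has odd prime order not dividing $p\,|\mathbb F^\times|$, and is non-trivial at $p$ and at $q$. The second has order at most $2$, and is chosen so that $(\psi_0\circ\det)\mathrm{Eis}(\eta)$ has sign $+$. Now fix $S$, with $q\notin S$.

We consider $\rho$ together with three further representations:
$$\psi_0^{-1},\qquad\psi_0^{-2},\qquad\rho^\vee\psi_0^{-2}.\tag{5.2}$$
For the first two take $F^+=0$. For the third take the $m$-dimensional step of its flag. In each case $\dim F^+\le d^+$.

Modify $\tau_0$ by inertia at the conductors of $\xi$ and $\psi_0$, and apply Chebotarev's theorem modulo $p^\nu$. This gives an ultraprime $\ell_0$ with $\xi(\ell_0)\ne1$ whose limiting Frobenius has no eigenvalue $1$ on any of the four representations.

Call $Q$ *admissible* if it contains $\ell_0$ and, for every other $\ell\in Q$, we have $\xi(\ell)\neq1$ and $\mathrm{Frob}_\ell$ generates $\Delta_{\ell_0,\nu}$. For such $\ell$, the inverse Euler factor of any $W$ is non-zero in $\Lambda_{\{\ell_0\}}$.

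**Lemma 5.1.** *Let $W$ be one of the four representations, $z$ a point, and $W_z=W\otimes z^{-1}$. Suppose that $W_z$ and $W_z^\vee(1)$ have infinite image, and that*
$$H^0(\mathbb Q_p,W_z/F^+)=H^2(\mathbb Q_p,F^+W_z)=0.$$
*Put $s=\dim H^1(C_\emptyset(W)\otimes_zE)$. Then there is an admissible $Q=\{\ell_0,\ell_1,\dots,\ell_s\}$ such that:*

*(i) the inverse Euler factors at $\ell_1,\dots,\ell_s$ vanish at $z$;*

*(ii) $H^1(C_Q(W)\otimes_zE)$ has dimension $s$;*

*(iii) the Bockstein map from this space to $H^2(C_Q(W)\otimes_zE)$, in the direction $\sum_{i\ge1}\partial/\partial y_{\ell_i}$, is injective.*

*Proof.* Let $\mathrm{Sel}$ and $\mathrm{Sel}^*$ be the Selmer groups of $W_z$ and $W_z^\vee(1)$. By the local hypotheses, they are $H^1$ and the dual of $H^2$ of $C_\emptyset(W)\otimes_zE$. The Euler characteristic formula gives $\dim\mathrm{Sel}^*\ge s$.

Let $H$ be the kernel of $G_{\mathbb Q}$ acting on $W_z\oplus\varepsilon$. The Lie algebra of $G_{\mathbb Q}/H$ is reductive. It acts semisimply and without invariants on $W_z$ and on $W_z^\vee(1)$. Its cohomology with these coefficients therefore vanishes, and Selmer classes restrict injectively to $H$. By irreducibility, the values on $H$ of a non-zero class span the representation.

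By (H4) there is $\tau\in G_{\mathbb Q(\mu_{p^\infty})}$ with one-dimensional coinvariants on $W_z$. Given non-zero $c\in\mathrm{Sel}$ and $c^*\in\mathrm{Sel}^*$, we can choose $g\in H$ such that $c(\tau g)$ and $c^*(\tau g)$ are both non-zero in the $\tau$-coinvariants.

Multiply $\tau g$ by inertia at $\ell_0$ and at the conductor of $\xi$, so as to meet the admissibility conditions. This does not change the two values. Chebotarev's theorem modulo $p^\nu$ now gives an ultraprime at which $c$ and $c^*$ have non-zero images in the one-dimensional groups $H^1_{\mathrm{ur}}$. It satisfies (i).

Repeat this $s$ times, choosing $c$ and $c^*$ in the kernels of the previous localisations. Localisation at $\ell_1,\dots,\ell_s$ is then bijective on $\mathrm{Sel}$ and surjective on $\mathrm{Sel}^*$. There is no local cohomology at $\ell_0$. By Poitou–Tate duality, removing the conditions at $Q$ does not enlarge $\mathrm{Sel}$. This is (ii).

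The Bockstein map is cup product with an additive character ramified at each $\ell_i$, $i\ge1$. Locally, this cup product maps $H^1_{\mathrm{ur}}$ isomorphically onto $H^2$. Since localisation is injective on $\mathrm{Sel}$, (iii) follows. ∎

Write $\operatorname{ord}_z$ for the order with respect to the maximal ideal of $R_{Q,z}$.

**Proposition 5.2.** *For every point $z$ there are admissible sets $Q_1\subset Q_2$ with the following properties.*

*(i) $Q_1=\{\ell_0,\dots,\ell_s\}$, where $\operatorname{ord}_za_{Q_1}=s$ and $P_{\ell_i}(z)=0$ for $i\ge1$.*

*(ii) There is a finite-order character $\psi_1$ of $\Gamma\times\mathbb Z_p^{Q_2}$ such that, with $\psi=\psi_0\psi_1$, the specialised complexes $C^S_{Q_2}$ for*
$$(z\psi)^{-1},\qquad(z\psi)^{-2},\qquad\rho^\vee z^{-1}\psi^{-2}$$
*have $H^1=0$.*

*Proof.* By (H1) and (H2), Lemma 5.1 applies to $\rho$ at $z$. Over $R_{Q_1,z}$ the complex becomes an $s\times s$ matrix with entries in the maximal ideal. Its derivative in one direction is invertible. This gives (i).

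For each $W$ in (5.2), apply the lemma at a general point. It gives an admissible $Q$ for which $H^1(C_Q(W))$ vanishes generically. This persists for larger admissible sets: set the new variables to zero, and use that the new inverse Euler factors are non-zero. The same holds for $C^S_Q(W)$.

Let $Q_2$ be the union of these three sets with $Q_1$. The specialisations of the three complexes have $H^1=0$ outside a hypersurface. Finite-order characters are Zariski dense, so a suitable $\psi_1$ exists. ∎

## 6. Denominators and the Siegel boundary

Fix a point $z$, and let $Q=Q_2$ and $\psi$ be as in Proposition 5.2. For large $\nu$ we view $\psi$ as a Dirichlet character. The sections at $S\setminus\{p\}$ are arbitrary. Our aim is the following bound.

**Theorem 6.1.** *There are denominators $D_\nu$ for $\pi$ whose limit generates $a_Q^SR_{Q,z}$.*

### 6.1. Degree shifting

The class $(\psi\circ\det)\mathrm{Eis}(\eta)$ has Galois representation $A\oplus B$, where
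$$A=\rho\psi,\qquad B=\eta\psi.$$
Its ordinary characters are
$$(\theta_1,\dots,\theta_N)=(\chi_1\psi,\dots,\chi_m\psi,\ B,\ \chi_{m+1}\psi,\dots,\chi_n\psi).$$
Let $\mathfrak n$ be the corresponding maximal ideal of $\mathbb T_{\mathrm{GL}_N}$.

Let $X=Y_{\mathrm{Sp}_{2N}}$ and $d=N(N+1)/2$. Take the tame level at $S\cup Q$ so deep that its intersection with the Siegel Levi fixes these classes. It may depend on $\nu$.

Put $u_i=\frac{N+1}2-i+\frac18$ for $i<N$, and $u_N=\frac{1-N}2-\frac38$. Order the $2N+1$ characters $\theta_i$, $1$, $\theta_i^{-1}$ by decreasing size of the numbers $u_i$, $0$, $-u_i$. We have
$$u_i+u_j<0\iff i+j\ge N+2\ \text{ or }\ \{i,j\}=\{1,N\}.\tag{6.1}$$
There are $b+1$ such pairs $i\le j$. So this ordering corresponds to a Weyl element $x$ for the Siegel parabolic with $d(x)=d-b-1$. Note that $u_{m+1}>0$.

The Satake transform and $x$ define a map from $\mathbb T=\mathbb T_{\mathrm{Sp}_{2N}}$ to $\mathbb T_{\mathrm{GL}_N}$. Let $\mathfrak m$ be the preimage of $\mathfrak n$. Its Galois representation is
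$$\bar A\oplus\bar B\oplus1\oplus\bar B^{-1}\oplus\bar A^\vee.$$
The five summands are irreducible and distinct. By (H3) and the choice of $\psi_0(q)$, the ideal $\mathfrak m$ is generic.

Let $\mathbf h$ be the image of $\mathbb T$ in $\prod_\Pi\overline{\mathbb Z}_p$, where $\Pi$ runs over the very regular cuspidal representations of our tame level that lift $\mathfrak m$. It is either zero or a reduced local ring, finite over the weight algebra.

**Proposition 6.2.** *The action of $\mathbb T$ on*
$$\mathcal K=\ker\big(\mathbf H^b(Y)^+_{\mathfrak n}\to\mathbf H^b(\bar e(P))\big)$$
*factors through $\mathbf h$.*

*Proof.* We localise all cohomology for $X$ at $\mathfrak m$. Write $P_j$ for the stabiliser of an isotropic $j$-space, and $P_{n,N}=P_n\cap P_N$. For strata in $\bar e(P_N)$, a prime on a cohomology group denotes the summand cut out by the spherical part of $\mathfrak n$. Put
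$$Z=e(P_N)\cup e(P_{n,N}),\qquad\mathcal U=Z\cup e(P_n).$$
Then $\mathcal U$ is open in $\partial X$, and $Z$ lies over $Y\cup e(P')$.

*Step 1: $\mathcal K$ is a subquotient of the image of $\mathbf H_c^{d-1}(Z)'\to\mathbf H^{d-1}(\bar e(P_N))'$.*

As $\bar A$ is irreducible, (O2) shows that the only proper faces of $\overline Y$ with cohomology at $\mathfrak n$ are $e(P)$ and $e(P')$. So $\mathcal K$ is the image of $\mathbf H^b_c(Y\cup e(P'))^+_{\mathfrak n}$. Now apply (O3), using strictness and $b+d(x)=d-1$.

*Step 2: every class in $\mathbf H_c^{d-1}(Z)'$ extends to $\mathbf H_c^{d-1}(\mathcal U)$.*

The obstruction factors through the connecting map
$$\mathbf H_c^{d-1}(e(P_{n,N}))'\to\mathbf H_c^d(e(P_n)).$$
This map is induced from the Levi subgroup $\mathrm{GL}_n\times\mathrm{SL}_2$ of $P_n$. By strictness it suffices to show that it vanishes on each graded piece.

There, by the Künneth formula, it is the identity on the $\mathrm{GL}_n$ factor tensored with the connecting map from the boundary of a modular curve to its compactly supported cohomology. On the primed summand, the torus of $\mathrm{SL}_2$ has residual Galois character $\bar B$.

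Boundary classes of degree $0$ have ordinary character reducing to $\bar B^{-1}$. But on each graded piece, the ordinary character of the $\mathrm{SL}_2$ factor is one of the first $N$ in our ordering. These reduce to $\bar B$ or to some $(\bar\chi_i\bar\psi)^{\pm1}$. By (H2) and the choice of $\psi_0(p)$, none equals $\bar B^{-1}$. So degree $0$ does not contribute.

Boundary classes of degree $1$ map to $H^2_c$ of the modular curve. This has residual eigensystem $\omega\oplus1\oplus\omega^{-1}$, which differs from $\bar B\oplus1\oplus\bar B^{-1}$. The obstruction therefore vanishes.

*Step 3: the dual of $\mathbf H^{d-1}(\bar e(P_N))'$ is torsion over the weight algebra.*

A characteristic zero eigensystem for $\mathrm{GL}_N$ lifting $\bar A\oplus\bar B$ has a cuspidal block of size at least $n\ge3$ [Fra]. The weights of that block satisfy purity. Each component of weight space contains algebraic weights for which no such block is pure. The claim follows from (O1) and (O3).

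*Step 4: conclusion.*

Extend the classes of Step 2 by zero to $\partial X$. By Steps 1–3, the dual of $\mathcal K$ is a subquotient of the torsion submodule of $\mathbf H^{d-1}(\partial X)^\vee$. Theorem 2.1 gives an exact sequence
$$0\to M_!\to\mathbf H_c^d(X)^\vee\to\mathbf H^{d-1}(\partial X)^\vee\to0,$$
where $M_!$ is dual to interior cohomology. The middle term is torsion-free, since by Theorem 2.1 it is the top homology of a complex of free modules.

At a Zariski dense set of very regular weights, $M_!$ specialises to the dual of ordinary cuspidal cohomology, on which $\mathbb T$ acts semisimply. So $\ker(\mathbb T\to\mathbf h)$ kills $M_!$. By torsion-freeness it kills the saturation of $M_!$, and hence the torsion submodule of the right-hand term. ∎

Let $\lambda_\nu:\mathbb T\to\Lambda_{Q,\nu}$ interpolate the eigenvalues of $(\psi\circ\det)\mathrm{Eis}(\eta)$. Let $I_\nu$ be the ideal generated by $\lambda_\nu(\ker(\mathbb T\to\mathbf h))$.

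**Corollary 6.3.** *Every element of $I_\nu$ is a denominator.*

*Proof.* Reduce $(\psi\circ\det)\mathrm{Eis}_{1,g}$ modulo integral classes, and use (O1) to remove the coefficient system. By Lemma 3.2 the resulting class lies in $\mathcal K$. An operator $t\in\mathbb T$ sends it to the reduction of $(\psi\circ\det)\mathrm{Eis}_{\lambda_\nu(t),g}$. Now apply Proposition 6.2. ∎

### 6.2. Construction of Selmer classes

Let $I\subset\Lambda_Q$ be the ideal of limits of elements of the $I_\nu$, and put $R=\Lambda_Q/I$. Theorem 6.1 follows from Corollary 6.3 and the next result.

**Proposition 6.4.** *The image of $a_Q^S$ in the localisation $R_z$ is zero.*

*Proof.* We may assume that $R_z\ne0$. For each $\nu$, consider the image of $\mathbf h[G_{\mathbb Q}]$ in $\prod_\Pi\operatorname{End}(r_\Pi)$. It is a Cayley–Hamilton algebra, finite over $\mathbf h$ [WE, Prop. 3.6]. By [BC, Thm. 1.4.4] it is a generalised matrix algebra. Its modules $\mathcal A_{ij}$ are indexed by the five blocks $A,B,1,B^{-1},A^\vee$.

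Put $\mathcal A'_{ij}=\sum_{k\ne i,j}\mathcal A_{ik}\mathcal A_{kj}$. Over a quotient of $\mathbf h$ where the trace is a sum of five blocks $r_i$, the products $\mathcal A_{ij}\mathcal A_{ji}$ vanish for $i\neq j$. For every module $M$ over this quotient there is a natural injection
$$\operatorname{Hom}(\mathcal A_{ij}/\mathcal A'_{ij},M)\hookrightarrow H^1\big(G_{\mathbb Q,S\cup Q},\operatorname{Hom}(r_j,r_i)\otimes M\big).\tag{6.2}$$
The resulting extensions are modules over the matrix algebra [BC, §1.5].

*Passing to the limit.* Apply (6.2) over the residue field. The right side has dimension bounded independently of $\nu$. Modulo the maximal ideal, $\mathcal A_{ij}$ is spanned by products of generators of the quotients $\mathcal A/\mathcal A'$ along paths with no repeated index. So the $\mathcal A_{ij}$ have boundedly many generators.

For each open ideal $\mathfrak a\supset I$, the map $\lambda_\nu$ induces $\mathbf h\to\Lambda_Q/\mathfrak a$ for almost all $\nu$. Base change along this map, take the ultraproduct over $\nu$, and then take the inverse limit over $\mathfrak a$. We obtain finitely generated $R$-modules, still written $\mathcal A_{ij}$. Their products, their Fitting ideals and the injection (6.2) all pass to the limit.

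*A Fitting ideal vanishes.* Put
$$\mathcal B=\bigoplus_{i\neq A,B}\mathcal A_{iB}/\mathcal A_{iA}\mathcal A_{AB}.$$
Work first at a fixed $\nu$, and suppose that $\mathcal A_{AB}\oplus\mathcal B$ has zero fibre at some $\Pi$. Then $r_\Pi$ contains a character lifting $\bar B$.

By the Jacquet–Shalika bounds for the transfer of $\Pi$, this character has Hodge–Tate weight $0$. Its restriction to $G_{\mathbb Q_p}$ is then the middle ordinary character, which is trivial. This contradicts the choice of $\psi_0(p)$.

So the Fitting ideal of $\mathcal A_{AB}\oplus\mathcal B$ vanishes at every $\Pi$, and is zero in $\mathbf h$. In the limit,
$$\operatorname{Fitt}_R(\mathcal A_{AB})\cdot\operatorname{Fitt}_R(\mathcal B)=0.\tag{6.3}$$

*The condition at $p$.* Let $\kappa_1,\dots,\kappa_{2N+1}$ be the ordinary characters in the chosen order. Each $r_\Pi$ is triangular, so
$$(g_1-\kappa_1(g_1))\cdots(g_{2N+1}-\kappa_{2N+1}(g_{2N+1}))=0\qquad(g_i\in G_{\mathbb Q_p}).$$
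The same identity holds on every extension arising from (6.2).

At $z$ the $\kappa_i$ are distinct, by regularity of the weight, (H2), and the choice of $\psi_0(p)$. Choose an element of the group algebra on which they take distinct values there. After localising at $z$, it splits the extension into eigenspaces. The identity shows that the sum of the first $k$ eigenspaces is $G_{\mathbb Q_p}$-stable for every $k$.

Thus, for $j=B$, the local cocycle takes values in the part of $\operatorname{Hom}(B,r_i)$ given by the characters of $r_i$ that precede $B$. By (6.1), this part is:

- zero for $i=1$ and $i=B^{-1}$;
- the $m$-dimensional step of the flag for $i=A$ and $i=A^\vee$.

These are the subspaces $F^+$ of §5. So the classes from (6.2) are Selmer classes after localising at $z$.

*Conclusion.* Localise everything at $z$. By Proposition 5.2(ii) and Nakayama's lemma, $\mathcal A_{iB}=\mathcal A'_{iB}$ for $i=1,B^{-1},A^\vee$. Substitute this relation into itself repeatedly. Products with a repeated index vanish, so
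$$\mathcal A_{iB}=\mathcal A_{iA}\mathcal A_{AB}\qquad(i\ne A,B).$$
Hence $\mathcal B=0$ and $\mathcal A'_{AB}=0$. By (6.3), $\operatorname{Fitt}(\mathcal A_{AB})=0$.

Finally, $\operatorname{Hom}(B,A)=\rho\eta^{-1}$. Let $\Phi$ be the square matrix representing $C^S_Q(\rho)$. By (H2), the Selmer group with coefficients in $M$ is
$$H^1(C^S_Q(\rho)\otimes M)=\operatorname{Hom}(\operatorname{coker}\Phi^t,M).$$
The natural injection (6.2) therefore gives a surjection $\operatorname{coker}\Phi^t\otimes R_z\to\mathcal A_{AB}$. It follows that $a_Q^S=\det\Phi$ lies in $\operatorname{Fitt}(\mathcal A_{AB})=0$. ∎

## 7. The main conjecture

### 7.1. Proof of Theorem A

Part (i) was proved in §4.3. For part (ii), fix a point $z$, and let $Q_1\subset Q_2$ be as in Proposition 5.2.

*The first divisibility.* For $v\in S\setminus\{p\}$, choose $f_v$ with small support in the open cell, so that its Whittaker function is $1$ at the identity. Choose a Kirillov function for $\varphi_v^\vee$ of small support, so that $Z_v$ is a constant.

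By Corollary 4.4 and (4.1), the limit of $F^S_{\varphi,Q_2}$ restricts to a non-zero element of $\Lambda[1/p]$. Here we use that the Euler factors of $\varphi$ at $Q_2$ are units. After twisting $\varphi$ by a character of $\Gamma$ of large finite order, this limit is a unit of $R_{Q_2,z}$, and $(\varphi,\pi)$ is in general position.

Apply Proposition 4.2 to the denominators of Theorem 6.1. It shows that $\mathcal L_{Q_2}^S$ divides $a_{Q_2}^S$ in $R_{Q_2,z}$. Cancelling the factors $P_v$ gives
$$a_{Q_2}=u\,\mathcal L_{Q_2},\qquad u\in R_{Q_2,z}.$$

Set $y_\ell=0$ for $\ell\in Q_2\setminus Q_1$. By (4.1) and (5.1), both sides acquire the same non-zero Euler factors. Cancelling them gives
$$a_{Q_1}=u_1\mathcal L_{Q_1},\qquad u_1\in R_{Q_1,z}.\tag{7.1}$$

*The second divisibility.* We claim that $\operatorname{ord}_z\mathcal L_Q\ge|Q|-1$ whenever $\ell_0\in Q\subset Q_1$. We argue by induction on $|Q|$, the case $|Q|=1$ being trivial. Expand $\mathcal L_Q$ as a power series at $z$.

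A monomial involving every $y_\ell$ with $\ell\ne\ell_0$ has degree at least $|Q|-1$. Any other monomial occurs in $\mathcal L_Q|_{y_\ell=0}=P_\ell\,\mathcal L_{Q\setminus\{\ell\}}$ for some $\ell\ne\ell_0$. Since $P_\ell(z)=0$, it has degree at least $1+(|Q|-2)$. This proves the claim.

Thus $\operatorname{ord}_z\mathcal L_{Q_1}\ge s=\operatorname{ord}_za_{Q_1}$, and $u_1$ is a unit.

In (7.1), set $y_{\ell_1}=\dots=y_{\ell_s}=0$ and cancel the Euler factors, which are non-zero in $\Lambda_{\{\ell_0\}}$. Then set $y_{\ell_0}=0$ and cancel the non-zero scalar $P_{\ell_0}$. We find that $a_\emptyset$ and $\mathcal L_\emptyset$ generate the same ideal of $R_{\emptyset,z}$.

As $\mathcal L_\emptyset\neq0$, the module $\mathcal X(\pi)$ is torsion. As $z$ was arbitrary, the two elements generate the same ideal of $\Lambda[1/p]$. ∎

### 7.2. Proof of the corollaries

*Corollary B.* Up to a constant and a change of variable, the branch of $L_p^-(\Pi)$ agrees with $L_p(\pi)$ at infinitely many characters. Hence they agree identically. By [LW], this branch interpolates all the critical values in question, and these values are non-zero. By (H2), the modifications at $p$ introduce no zero. So the Selmer complex is acyclic at the corresponding points. Again by (H2), its $H^1$ and the dual of its $H^2$ are the two Bloch–Kato groups. ∎

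*Corollary C.* The representation is cuspidal by [NT], and satisfies (LG) since it is essentially self-dual. If $f$ has weight $k$, the $h_i$ are the integers $j(k-1)-1$ with $|j|\le m$. So the representation is spaced, and the parity of $\theta$ makes it critical. No $h_i$ equals $0$ or $1$, which gives (H2) for large $p$.

For large $p$, the image of $G_{\mathbb Q^{\mathrm{ab}}}$ under $\rho_f$ contains a conjugate of $\mathrm{SL}_2(\mathbb Z_p)$ [Rib]. This gives (H1), and a unipotent element gives $\tau_1$. An inertia element on which $\theta$ is non-trivial gives $\tau_0$. For (H3), choose $q$ with $\bar\rho_f(\mathrm{Frob}_q)$ scalar, $\theta(q)\neq1$, and $q$ of large order modulo $p$. ∎
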